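\documentclass[10pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\dd{{\mathbf d}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}

\title{Sharp incidence exponents for lines in regular complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that $m$ points and $n$ lines of a regular linear line complex, over a field of characteristic zero, have $O_\varepsilon(m^{1/2+\varepsilon}n^{2/3}+m^{1+\varepsilon}+n)$ incidences. Up to $\varepsilon$, this is best possible for all $m$ and $n$, and it is new even over the reals. In characteristic $p$ we prove the bound $O((mn)^{3/5}+mn/p^2+m+n)$, with no restriction on $m$ or $n$. Both estimates improve the main term of Rudnev's bound $O(m^{3/4}n^{1/2}+m+n)$. It follows that a set of $n\leq p^2$ points in $\F^3$, with at most $n^{1/2}$ of them on an isotropic line, realises any given distance $O(n^{3/2})$ times.
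\end{abstract}
\maketitle

\section{Introduction}
The single distance problem of Erd\H os \cite{E} asks how often one distance can occur among $n$ points. In three dimensions it can be turned into a question about intersections of lines. Zahl \cite{Za} did this to prove the bound $O(n^{3/2})$ for nonzero square distances, over fields where $-1$ is not a square. The lines that arise belong to regular linear complexes, and Rudnev \cite{Ru} treated the remaining fields and distances by proving an incidence bound for such lines. In this note we find the correct exponents for that incidence problem in characteristic zero, and improve the known ones in positive characteristic.

\medskip
The characteristic of the field $\F$ is denoted by $p$. In characteristic zero, terms and constraints involving $p$ are to be omitted. We write $\ll$ or $O(\cdot)$ for inequalities up to a constant factor, and $[k]=\{1,\ldots,k\}$.

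A {\em regular linear line complex} is the set of lines in $\P^3$ on which a given nondegenerate alternating form on $\F^4$ vanishes. Equivalently, it is a section of the Klein quadric by a non-tangent hyperplane. In suitable affine coordinates, two points $q=(x,y,z)$ and $q'=(x',y',z')$ lie on a line of the complex if and only if
\begin{equation}\label{e:form}
\Omega(q,q'):=z-z'+x'y-xy'
\end{equation}
is zero. The lines of the complex on which $x$ is not constant are
\begin{equation}\label{e:line}
y=\lambda+wx,\qquad z=\mu+\lambda x .
\end{equation}
Through each point there is exactly one such line of each {\em slope} $w$.

\begin{theorem}[Rudnev \cite{Ru}]\label{t:ru}
There are $O(m^{3/4}n^{1/2}+m+n)$ incidences between $m$ points and $n\leq p^{4/3}$ lines of a regular linear complex.
\end{theorem}

Rudnev deduced the bound $O(n^{8/5})$ for a single distance. He observed that exchanging $m$ and $n$ in the estimate, which gives the Guth--Katz bound \cite{GK}, would lead to $O(n^{3/2}\log n)$. Since then, Lewko \cite{Le} has proved the Szemer\'edi--Trotter theorem over arbitrary fields; see also Miao and Xie \cite{MX}. Building on this, Pham, Shen, Tran and Xue \cite{PSTX} obtained the Guth--Katz bound $O(m^{1/2}n^{3/4}+m+n)$ for any $n<p^2/6$ lines in $\F^3$ with $O(n^{1/2})$ of them in a plane.

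More is known over the reals. Sharir, Solomon and Zlydenko \cite{SSZ} used polynomial partitioning to prove the bound $O((mn)^{3/5}+m+n)$ for tangencies between $m$ directed points and $n$ circles, which is the form the problem takes in Lie circle geometry. In the other direction, Solomon and Zhang \cite{SZ} constructed configurations on a quadric threefold whose duals have $\gg m^{1/2}n^{2/3}$ incidences. For $m=n$, the known upper exponents were thus $5/4$ in general and $6/5$ in the real setting, against the lower exponent $7/6$.

\medskip
Our main result is that the lower bound gives the true exponents in characteristic zero.

\begin{theorem}\label{t:zero}
Let $\F$ have characteristic zero and let $\varepsilon>0$. The number of incidences between $m$ points and $n$ lines of a regular linear complex in $\P^3$ is
$$
O_\varepsilon\big(m^{1/2+\varepsilon}n^{2/3}+m^{1+\varepsilon}+n\big).
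$$
\end{theorem}

The second result holds over every field, and is used in proving the first.

\begin{theorem}\label{t:all}
Over any field, the number of incidences between $m$ points and $n$ lines of a regular linear complex in $\P^3$ is
$$
O\Big((mn)^{3/5}+\frac{mn}{p^2}+m+n\Big).
$$
\end{theorem}

In the corollaries $p\neq2$. Put $\|a\|=a_1^2+a_2^2+a_3^2$ for $a\in\F^3$. A line in $\F^3$ is {\em isotropic} if its direction vector $v$ has $\|v\|=0$.

\begin{corollary}\label{c:iso}
Theorems \ref{t:zero} and \ref{t:all} also hold for incidences between $m$ isotropic lines and $n$ points in $\F^3$. The bound of Theorem \ref{t:zero} holds for tangencies between $m$ directed points and $n$ circles in $\R^2$.
\end{corollary}

\begin{corollary}\label{c:dist}
Let $A\subset\F^3$ consist of $n\leq p^2$ points, at most $n^{1/2}$ of which lie on any isotropic line. Then for every $t\in\F$,
$$
|\{(a,a')\in A\times A:\ \|a-a'\|=t\}|\ll n^{3/2}.
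$$
\end{corollary}

\begin{remark}
Take the points $[k]\times[2kr]\times[2k^2r]$ and the lines \eqref{e:line} with $w\in[r]$, $\lambda\in[kr]$, $\mu\in[k^2r]$. Then $m=4k^4r^2$ and $n=k^3r^3$, and there are $k^4r^3=\frac12m^{1/2}n^{2/3}$ incidences. This covers the range $m^{3/4}\leq n\leq m^{3/2}$, outside which $m+n$ dominates. So Theorem \ref{t:zero} is sharp up to $\varepsilon$ for all $m,n$. Random sets of points and lines over $\F_p$ show that Theorem \ref{t:all} is sharp when $m,n\leq p^3$ and $mn\geq p^5$.

We do not determine the optimal bound for smaller sets in characteristic $p$. It cannot be the bound of Theorem \ref{t:zero} plus $mn/p^2$: let $z$ and $\mu$ run through $\F_p$ in the example above, with $k=r=\lfloor p^{2/5}\rfloor$. Also, the proof of Theorem \ref{t:zero} gives no explicit constant, and because of the term $m^{1+\varepsilon}$ the theorem says nothing about points lying on boundedly many lines.
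\end{remark}

Theorem \ref{t:all} is proved by Lewko's interpolation with a slope variable \cite{Le}, followed by a Wronskian count on a single line. Wronskians are used for a similar purpose in \cite{PSTX}.

The proof of Theorem \ref{t:zero} is metric. Suppose each line has $k$ points and each point lies on $r$ lines. We must show that $m$ is at least about $k^4r^2$. The lines of the complex are the horizontal lines of the Heisenberg group, and the exponent $4$ is its homogeneous dimension. We select two families of lines whose slopes are constant up to a relative error $\delta$. Between scales $R$ and $\delta R$ they behave like the cosets of two one-parameter subgroups, and a two-step argument of Szemer\'edi--Trotter type produces the exponent $4$ (Lemma \ref{l:window}). We then add over such windows of scales, paying for the selection of slopes only once. Since the points need not be well spaced, the scales are adapted to them (Lemma \ref{l:tree}), and we show that only boundedly many windows matter (Lemma \ref{l:few}).

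Several ingredients have precedents. The link between planar incidences and the Heisenberg group appears in \cite{FOP}. Freezing directions over blocks of scales is familiar from \cite{Gu} and \cite{HS}, and discs of bounded overlap adapted to a finite subset of $\C$ were used in \cite{So}. For bookkeeping we use Hrushovski's coarse dimension \cite{Hr}, in the manner of Bays and Breuillard \cite{BB}.

\section{Proofs}

Let $Q$ be the set of points, $L$ the set of lines and $I$ the number of incidences. We may take $\F$ algebraically closed. The symplectic group is connected, and is transitive on points and on lines of the complex. After applying a generic element of it, all points of $Q$ are affine and all lines of $L$ have the form \eqref{e:line}.

\begin{proof}[Proof of Theorem \ref{t:all}]
Put $r=I/(4m)$ and $k=I/(4n)$. We may assume $r,k\geq12$. Repeatedly delete points lying on fewer than $r$ lines, and lines containing fewer than $k$ points. At most $I/2$ incidences are lost, so a nonempty configuration remains, and we work with it. Let
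$$
e=\lfloor r/2\rfloor,\qquad D=\big\lceil\sqrt{12n/r}\,\big\rceil\ll\sqrt{n/r}.
$$
If $D\geq p$, then $r\ll n/p^2$, so $I\ll mn/p^2$. Assume therefore that $D<p$.

Consider polynomials $F(x,y,z,w)$ of degree at most $D$ in $(x,y,z)$ and at most $e$ in $w$, and set
$$
G(x,w,\lambda,\mu)=F(x,\lambda+wx,\mu+\lambda x,w).
$$
This is an invertible polynomial change of variables, and $\deg_xG\leq D$. Say that $F$ vanishes on the line $(w,\lambda,\mu)$ if $G(\cdot,w,\lambda,\mu)=0$. As $(e+1)\binom{D+3}{3}>n(D+1)$, some nonzero $F$ vanishes on all our lines. Take one of least total degree. It is neither a constant nor a $p$th power, so one of its partial derivatives is nonzero. By minimality, this derivative fails to vanish on one of the lines, say $\ell$. Since $G_x$ vanishes on $\ell$, the restrictions $g_0(x),g_1(x),g_2(x)$ of $G_w,G_\lambda,G_\mu$ to $\ell$ are not all zero.

Let $(x_0,y_0,z_0)$ be one of our points on $\ell$, and put
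$$
\Phi(s,w)=F\big(x_0+s,\ y_0+ws,\ z_0+(y_0-wx_0)s,\ w\big).
$$
The coefficient of $s^j$ has degree at most $e+j$ in $w$. It vanishes at the slopes of the lines through the point, of which there are at least $r$. Hence $s^e$ divides $\Phi$. On the other hand,
$$
\Phi(s,w)=G(x_0+s,\ w,\ y_0-wx_0,\ z_0-x_0y_0+wx_0^2).
$$
Differentiating in $w$ at the slope of $\ell$, we get
\begin{equation}\label{e:div}
(x-x_0)^e\ \text{ divides }\ g_0(x)-x_0g_1(x)+x_0^2g_2(x).
\end{equation}

The span of $g_0,g_1,g_2$ has a basis of polynomials with distinct degrees, all less than $p$. The Wronskian of this basis has degree at most $3D$. It is nonzero, as its leading coefficient is a nonzero multiple of the Vandermonde determinant of the degrees. For all but at most two values of $x_0$, the combination in \eqref{e:div} is nonzero and can be included in a basis. The Wronskian then vanishes at $x_0$ to order at least $e-2$. Therefore $(k-2)(e-2)\leq3D$. This gives $k^2r^3\ll n$, that is, $I^5\ll m^3n^3$.
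\end{proof}

We turn to Theorem \ref{t:zero}. A finite configuration in characteristic zero is defined over a finitely generated field, which embeds in $\C$. So let $\F=\C$, and put $N=m+n$. The first lemma supplies scales adapted to an arbitrary finite set.

\begin{lemma}\label{l:tree}
Let $\theta>0$, let $N$ be large in terms of $\theta$, and let $W\subset\C$ with $1\leq|W|\leq N$. There are successively finer partitions of $W$, of levels $0,1,\ldots,J=\lceil3/\theta\rceil$, and a radius $\rad U>0$ for each part $U$, such that:
\begin{enumerate}
\item[(i)] level $0$ consists of $W$, with $\rad W\geq1$, and level $J$ consists of singletons;
\item[(ii)] each part splits into at most $N^\theta$ parts at the next level;
\item[(iii)] $\operatorname{diam}U\leq\rad U$, and radii do not increase on passing to subparts;
\item[(iv)] a set of diameter at most $\varrho$ meets $O_\theta(1)$ parts of radius at least $\varrho$.
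\end{enumerate}
\end{lemma}

We call this a {\em tree of step $\theta$} on $W$.

\begin{proof}
Let $M=\lceil N^{\theta/3}\rceil$. We describe how to split a set $W$ with $|W|\geq2$ once. Put $h=\lceil|W|/M\rceil<|W|$. For $\xi\in W$, let $s(\xi)>0$ be the least radius of a closed disc about $\xi$ containing more than $h$ points of $W$. The function $s$ is $1$-Lipschitz. Let $t(\xi)$ be the power of $2$ in $(s(\xi)/8,s(\xi)/4]$.

Divide the values of $t$ greedily into intervals, each of which either is a single value or accounts for at most $h$ points. Two neighbouring intervals together account for more than $h$ points, so there are $O(M)$ intervals. If an interval has largest value $R$, partition the corresponding points by a square grid of side $R$, and give these parts radius $2R$.

Each part has at most $h$ points; for a single-value interval this holds because the diameter of the part is less than $s(\xi)$. Choose one point from each part belonging to a given interval. The discs of radius $8R$ about them have bounded overlap, and each contains more than $h$ points. So an interval gives $O(M)$ parts, and there are $O(M^2)\leq N^\theta$ parts in all.

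Let $S\subset W$ have diameter at most $\varrho$. By the Lipschitz property, $t$ takes $O(1)$ values that are at least $\varrho/2$ on $S$. At most one interval contains both a value below $\varrho/2$ and a value at least $\varrho/2$. Thus $O(1)$ intervals with $2R\geq\varrho$ are represented in $S$, and each has $O(1)$ parts meeting $S$.

Start with $\rad W=\max(1,\operatorname{diam}W)$ and iterate the splitting $J$ times, leaving singletons unchanged. Whenever a radius exceeds that of the parent, reduce it to that of the parent. As $M^J\geq N$, we end with singletons. Property (iv) follows by induction on the level, since the parent of a part counted in (iv) is also counted.
\end{proof}

We will argue by contradiction, from a sequence of configurations $(Q,L)$ with $N\to\infty$. Let us recall the language of coarse dimension; see \cite{Hr} and \cite[Section 2]{BB}.

Consider the hereditarily finite sets over $\C$, equipped with membership, cardinality, the field operations, the absolute value, the order and logarithm on $\R$, and a well-ordering. Lines are coded by triples $(w,\lambda,\mu)$. Take an ultrapower along a nonprincipal ultrafilter on $\mathbb N$. It is $\aleph_1$-saturated, and we call its elements {\em objects}. Our sequences become objects $Q,L,N$, which we name by constants. The well-ordering makes choices definable, such as that of a tree on a given set, or of the ``first'' element of a part. Until the end of the proof of Theorem \ref{t:zero}, sets and complex numbers are taken in the ultrapower. Levels, steps and the constants implied by $\ll$ are standard, and steps are rational.

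For a set $S$, let $\dim S$ be the standard part of $\log|S|/\log N$. For objects $a,c$, put
$$
\dd(a|c)=\inf\{\dim S:\ a\in S,\ S\text{ is definable from }c\}.
$$
This behaves like normalised conditional entropy. All the objects that we use are definable from finitely many elements of $Q\cup L$, so have finite dimension. We say that $c$ {\em determines} $a$ if $\dd(a|c)=0$. This holds, in particular, when $c$ defines a list of $O(1)$ candidates for $a$. Two objects are {\em conjugate over $c$} if they satisfy the same formulas with parameter $c$. Conjugate tuples have the same dimensions. The following facts are standard.

\begin{enumerate}
\item[(D1)] $\dd(a,b|c)=\dd(a|c)+\dd(b|a,c)$, and $\dd(a|b,c)\leq\dd(a|c)$.
\item[(D2)] A nonempty set $S$ definable from $c$ has an element $a$ with $\dd(a|c)=\dim S$. For any $a,b,c$, there is a conjugate $a'$ of $a$ over $c$ which is {\em independent} of $b$ over $c$, that is, $\dd(a'|b,c)=\dd(a'|c)$.
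\item[(D3)] If $a,a'$ are conjugate over $c$, then for any $b$ there is $b'$ such that $(a,b)$ and $(a',b')$ are conjugate over $c$.
\end{enumerate}

Here (D1) comes from counting pairs fibre by fibre, and (D3) from saturation. Fact (D2) follows from saturation too, since a set cannot be covered by finitely many sets of smaller dimension. By (D1), independence is symmetric and passes to definable functions of the objects. Applying (D3) to find $(a,a'')$ conjugate to $(a',a)$, we also obtain:

\begin{enumerate}
\item[(D4)] Given a real function $\varphi$ definable from $c$, a conjugate $a'$ of $a$, independent of $a$ over $c$, can be chosen with $\varphi(a')\leq\varphi(a)$. It can also be chosen with $\varphi(a')\geq\varphi(a)$.
\end{enumerate}

We often suppress a fixed tuple of parameters, the {\em base}. Definability, conjugacy and dimension are then relative to it, and $\dd(a)$ is the dimension of $a$ over the base. Everything below holds over any base.

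Let $q\in Q$ lie on $\ell\in L$. Theorem \ref{t:all}, applied to definable sets containing $q$ and $\ell$, gives
$$
\dd(q,\ell)\leq\max\big\{\tfrac35(\dd(q)+\dd(\ell)),\ \dd(q),\ \dd(\ell)\big\}.
$$
By (D1), it follows that
\begin{equation}\label{e:weak}
\dd(q)\geq3\dd(q|\ell)+2\dd(\ell|q)\qquad\text{if }\ \dd(q|\ell)>0,\ \dd(\ell|q)>0.
\end{equation}
Our task is to replace the $3$ by $4$.

Let $\xi\in\C$ be a definable function of $q$ or of $\ell$. A {\em tree for $\xi$} is a definable tree on a set containing $\xi$. We write $\xi^{(j)}$ for the part of level $j$ containing $\xi$. For a tree of step $\theta$ and any object $c$, we have:

\begin{enumerate}
\item[(T1)] As $j$ goes from $0$ to $J$, the quantity $\dd(\xi^{(j)}|c)$ increases from $0$ to $\dd(\xi|c)$, by at most $\theta$ per level.
\item[(T2)] If $c$ defines a set of diameter $O(\rad\xi^{(j)})$ containing $\xi$, then $c$ determines $\xi^{(j)}$.
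\item[(T3)] If $\dd(\xi^{(j)}|c)>0$, then $\xi$ has a conjugate $\xi'$ over $c$ for which $|\xi-\xi'|/\rad\xi^{(j)}$ exceeds every standard number.
\end{enumerate}

The first two follow from Lemma \ref{l:tree}. For (T3), use (D4) to take an independent conjugate with $\rad\xi'^{(j)}\geq\rad\xi^{(j)}$. If the ratio were bounded, then $\xi$ would determine $\xi'^{(j)}$ by (T2), contrary to independence.

The next lemma concerns a planar incidence. Each scale at which the points on a line separate reveals some information about its slope, and this can happen only boundedly many times.

\begin{lemma}\label{l:few}
Let $(P,\Lambda)$ be $(q,\ell)$ or $(\ell,q)$. Suppose that $\upsilon=\sigma\xi+\tau$, where the numbers $\xi,\upsilon$ are definable from $P$, and $\sigma\neq0$ and $\tau$ are definable from $\Lambda$. Let $0<\delta\leq1$. Let $u$ be definable from $\Lambda$, and determined by every set $S$ such that
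$$
\sigma\in S\subset\{\zeta:\ |\zeta-\sigma|\leq\delta|\sigma|/2\}.
$$
Suppose that a tree for $\xi$ has levels $k_1<\cdots<k_T$ for which the numbers $f_t=\dd(\xi^{(k_t)}|\Lambda)$ strictly increase, and $\rad\xi^{(k_{t+1})}\leq\delta\rad\xi^{(k_t)}$. Then
$$
(T-3)\,\dd(u|P)\leq2.
$$
\end{lemma}

\begin{proof}
Assume $T\geq4$. Take a tree for $\upsilon$ whose step is less than every difference $f_{t+1}-f_t$. For $t<T$, let $i_t$ be the first level with $\dd(\upsilon^{(i_t)}|\Lambda)>f_t$. It exists because $\dd(\upsilon|\Lambda)=\dd(\xi|\Lambda)$, and (T1) gives $\dd(\upsilon^{(i_t)}|\Lambda)<f_{t+1}$. The pair $(\Lambda,\xi^{(k_t)})$ does not determine $\upsilon^{(i_t)}$, so by (T2),
\begin{equation}\label{e:radii}
\rad\upsilon^{(i_t)}<|\sigma|\rad\xi^{(k_t)}.
\end{equation}
By (T2) again, $(\Lambda,\upsilon^{(i_t)})$ determines $\xi^{(k_t)}$. Thus $A_t=(\xi^{(k_t)},\upsilon^{(i_t)})$ satisfies $\dd(A_t|\Lambda)<f_{t+1}$.

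Let $2\leq t\leq T-2$. Then $\dd(\xi^{(k_t)}|\Lambda,A_{t-1})>0$. By (T3) and (D3), there is a conjugate $P'$ of $P$ over $(\Lambda,A_{t-1})$, with corresponding numbers $\xi',\upsilon'$, such that $|\xi-\xi'|\geq10\rad\xi^{(k_t)}$. The set
$$
S=\Big\{\frac{\zeta_2-\upsilon'}{\zeta_1-\xi'}:\ \zeta_1\in\xi^{(k_{t+1})},\ \zeta_2\in\upsilon^{(i_{t+1})}\Big\}
$$
is definable from $(P',A_{t+1})$ and contains $\sigma=(\upsilon-\upsilon')/(\xi-\xi')$. By \eqref{e:radii} and the assumption on radii, the numerators and denominators differ from those of $\sigma$ by relative errors at most $\delta/10$. So $S$ determines $u$. As $A_{t-1}$ is definable from $P'$, and also from $A_{t+1}$, we get
$$
\dd(u|P)=\dd(u|P')\leq\dd(A_{t+1}|P')\leq\dd(A_{t+1})-\dd(A_{t-1}).
$$
Sum over $t$, and use $\dd(A_t)\leq\dd(P)\leq1$.
\end{proof}

We use this first to strengthen (T2): along a line, an approximate position determines the part even if the accuracy of the approximation is not known.

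\begin{lemma}\label{l:near}
Let $q=(x,y,z)\in Q$ lie on a line $\ell\in L$ of the form \eqref{e:line}. Take a tree for $x$ of step $\theta<\dd(\ell|q)$. If $(\ell,c)$ defines a number $o$ with $|x-o|\ll\rad x^{(j)}$, then $(\ell,c)$ determines $x^{(j)}$.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. The hypothesis for $j$ implies that for $j-1$, so $(\ell,c)$ determines $x^{(j-1)}$. Add $x^{(j-1)}$ to the base. This changes neither $\dd(\ell|q)$ nor $\dd(x^{(j)}|\ell,c)$.

Suppose the latter is positive. By (D4), take an independent conjugate $x'$ of $x$ over $(\ell,c)$ such that $U=x'^{(j)}$ has $\rad U\leq\rad x^{(j)}$. Then
\begin{equation}\label{e:pos}
\dd(x^{(j)}|\ell,c,U)>0.
\end{equation}
In particular $U\neq x^{(j)}$. Let $x_0$ be the first element of $U$. Since $|x'-o|\ll\rad U$, we have
$$
0<|x-x_0|\ll\rad x^{(j)}.
$$

Add $U$ to the base. Its dimension was at most $\theta$, so we still have $\dd(w|q)=\dd(\ell|q)>0$. Apply Lemma \ref{l:few} with $(P,\Lambda)=(\ell,q)$ to the relation
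$$
\lambda+wx_0=(x_0-x)w+y,
$$
taking $\xi=w$, $\sigma=x_0-x$, $\delta=1$ and $u=\lfloor\log_2|x-x_0|\rfloor$. By (T1), a tree for $w$ of small step allows $T$ to be as large as we wish. Hence $\ell$ determines $u$. But $u$ and $x_0$ confine $x$ to a set of diameter $O(\rad x^{(j)})$. By (T2), this contradicts \eqref{e:pos}.
\end{proof}

Next we introduce the Heisenberg metric. The form \eqref{e:form} is preserved by the {\em translations} $q\mapsto(x-x_0,y-y_0,\Omega(q,q_0))$. It is multiplied by $\det M$ if we apply a matrix $M\in GL_2(\C)$ to $(x,y)$ and multiply $z$ by $\det M$. Let $(X,Y,Z)$ be coordinates obtained by definable changes of these kinds, with $\Omega$ given by \eqref{e:form} in the new coordinates. Lemma \ref{l:near} applies equally to $X$ or $Y$, provided that this coordinate is not constant on $\ell$. For $a,b>0$, put
$$
\dist_{a,b}(q,q')=\max\Big\{\frac{|X-X'|}{a},\ \frac{|Y-Y'|}{b},\ \sqrt{\frac{|\Omega(q,q')|}{ab}}\Big\}.
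$$
The triangle inequality follows from \eqref{e:form}, after translating the intermediate point to the origin. The third term vanishes for two points on a line of the complex. By translation, scaling and compactness, a set of diameter $O(1)$ contains $O(1)$ points of any $1$-separated set, uniformly in $a,b$.

Choose a maximal $1$-separated subset of $Q$, definably in $a,b$, and let the {\em cell} $[q]_{a,b}$ be its first point within distance $1$ of $q$. Write $[q]_a=[q]_{a,a}$. Then:
\begin{enumerate}
\item[(C)] The numbers $a,b$, together with a set of $\dist_{a,b}$-diameter $O(1)$ containing $q$, determine $[q]_{a,b}$.
\end{enumerate}

\begin{lemma}\label{l:window}
Let $R>0$, $0<\delta\leq1$ and a point $q_0$ be definable. Let $q\in Q$ satisfy $\dist_{R,R}(q,q_0)\leq1$ and lie on lines $\ell_1,\ell_2\in L$, where
$$
|dY/dX|\ll\delta\ \text{ on }\ell_1,\qquad|dX/dY|\ll\delta\ \text{ on }\ell_2.
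$$
Put $C=[q]_{\delta R}$ and $\alpha_\nu=\dd(C|\ell_\nu)$. If $\alpha_\nu>0$ and $\dd(\ell_\nu|q)>0$ for $\nu=1,2$, then
$$
\dd(C)\geq2\alpha_1+2\alpha_2,\qquad\dd(q)\geq2\alpha_1+2\alpha_2+2\dd(\ell_1|q).
$$
\end{lemma}

\begin{proof}
Translate and scale so that $q_0=0$ and $R=1$. Take trees on the sets of $X$-coordinates and $Y$-coordinates of the points of $Q$ in the unit ball. Let their step $\theta$ be smaller than $\alpha_\nu/3$ and $\dd(\ell_\nu|q)$ for $\nu=1,2$. Put
$$
\phi(j)=\dd(X^{(j)}|\ell_1),\qquad\psi(i)=\dd(Y^{(i)}|\ell_2).
$$
Let $j^*,i^*$ be the last levels with $\rad X^{(j^*)}\geq\delta$ and $\rad Y^{(i^*)}\geq\delta$. By (C), the line $\ell_1$ and the part of level $\min(j^*+1,J)$ containing $X$ determine $C$. The same holds for $\ell_2$ and $Y$. Hence
\begin{equation}\label{e:reach}
\phi(j^*)\geq\alpha_1-\theta,\qquad\psi(i^*)\geq\alpha_2-\theta.
\end{equation}

For $j\leq j^*$ and $i\leq i^*$, define the box
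$$
B(j,i)=\big(X^{(j)},\,Y^{(i)},\,[q]_{a,b}\big),\qquad a=\rad X^{(j)},\quad b=\rad Y^{(i)}.
$$
Since $a,b\geq\delta$, properties (T2) and (C) give the following.
\begin{itemize}
\item $C$ determines every box, and $B(j,i)$ determines $B(j_0,i_0)$ for $j_0\leq j$, $i_0\leq i$.
\item $\ell_1$ determines $Y^{(i)}$, as $Y$ varies by $O(\delta)$ on $\ell_1$ within the unit ball. Moreover, $(\ell_1,X^{(j)})$ determines $B(j,i)$.
\item Likewise, $\ell_2$ determines $X^{(j)}$, and $(\ell_2,Y^{(i)})$ determines $B(j,i)$.
\end{itemize}

We claim that for $j_0\leq j\leq j^*$ and $i_0\leq i\leq i^*$,
\begin{equation}\label{e:step}
\phi(j)>\phi(j_0)\quad\Longrightarrow\quad\dd(B(j,i))-\dd(B(j_0,i_0))\geq2\big(\psi(i)-\psi(i_0)\big).
\end{equation}
The idea is to find two copies of $\ell_2$ which together determine the box.

Write $B=B(j,i)$ and $B_0=B(j_0,i_0)$, let $a,b$ be the radii of $B$, and put $\beta=\psi(i)-\psi(i_0)$. We have
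$$
\dd(X^{(j)}|\ell_1,B_0,Y^{(i)})=\phi(j)-\phi(j_0)>0.
$$
By (T3) and (D3), there is a conjugate $(q',\ell')$ of $(q,\ell_2)$ over $(\ell_1,B_0,Y^{(i)})$ such that $H=|X-X'|$ exceeds every standard multiple of $a$. Note that $q'\in\ell_1$. By (D2), there is a conjugate $(q'',\ell'')$ of $(q,\ell_2)$ over $(B,B_0)$ which is independent of $\ell'$ over $(B,B_0)$. The coordinates $Y,Y',Y''$ all lie in $Y^{(i)}$, and $|X-X''|\leq a$. Since $\dd(Y^{(i)}|\ell_2,B_0)=\beta$, conjugacy gives
\begin{equation}\label{e:two}
\dd(B|\ell',B_0)\geq\beta,\qquad\dd(B|\ell'',B_0)\geq\beta.
\end{equation}

Let $q'(t)\in\ell'$ and $q''(t)\in\ell''$ be the points with $Y$-coordinate $t$. Consider
$$
g(t)=\Omega(q''(t),q'(t))=\big(Z''(t)-tX''(t)\big)-\big(Z'(t)-tX'(t)\big).
$$
This is a polynomial of degree at most two, definable from $(\ell',\ell'')$. On a line of the complex, $dZ=Y\,dX-X\,dY$. So for $|t|\leq1$,
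$$
\frac{dg}{dt}=2\big(X'(t)-X''(t)\big)=2(X'-X)+O(a).
$$
A difference quotient of $g$ equals its derivative at the midpoint. Therefore
\begin{equation}\label{e:trans}
|g(t_1)-g(t_2)|\geq H|t_1-t_2|\qquad\text{for }\ |t_1|,|t_2|\leq1.
\end{equation}
In the sequence $q'',\,q,\,q',\,q'(Y'')$, consecutive points are at $\dist_{H,b}$-distance $O(1)$. Indeed, the first two share the cell $[q]_{a,b}$, the middle two lie on $\ell_1$, and the last two lie on $\ell'$. By the triangle inequality, $|g(Y'')|\ll Hb$.

Let $o$ be the first point minimising $|g|$ on the set underlying the tree for $Y$. By \eqref{e:trans}, $|Y''-o|\ll b$. Lemma \ref{l:near}, applied to $(q'',\ell'')$ with $c=\ell'$, shows that $(\ell',\ell'')$ determines $Y^{(i)}$. Hence it determines $B$. With all dimensions taken over $B_0$, (D1) and independence now give
$$
\dd(B|\ell')=\dd(\ell''|\ell')-\dd(\ell''|B,\ell')\leq\dd(\ell'')-\dd(\ell''|B)=\dd(B)-\dd(B|\ell'').
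$$
Together with \eqref{e:two}, this proves \eqref{e:step}. The symmetry $(X,Y,Z)\mapsto(Y,X,-Z)$ shows that \eqref{e:step} also holds with the increments of $\phi$ and $\psi$ exchanged.

Let $j_1$ be the first level with $\phi(j_1)>0$. Let $j_2$ and $i_1$ be the last levels with $\phi(j_2)<\phi(j^*)$ and $\psi(i_1)<\psi(i^*)$. By (T1) and \eqref{e:reach},
$$
\phi(j_1)\leq\theta,\qquad\phi(j_2)\geq\alpha_1-2\theta,\qquad\psi(i_1)\geq\alpha_2-2\theta,
$$
and in particular $j_1\leq j_2$. Apply \eqref{e:step} from $(0,0)$ to $(j_1,i_1)$, and its symmetric form from $(j_1,i_1)$ to $(j_2,i^*)$. For $B^*=B(j_2,i^*)$, this yields
$$
\dd(C)\geq\dd(B^*)\geq2\alpha_1+2\alpha_2-10\theta.
$$
Finally, $\dd(q|\ell_1,B^*)\geq\phi(j^*)-\phi(j_2)>0$. As $B^*$ is definable from $q$, inequality \eqref{e:weak} over $B^*$ gives
$$
\dd(q)-\dd(B^*)=\dd(q|B^*)\geq2\dd(\ell_1|q).
$$
Both claims follow on letting $\theta\to0$.
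\end{proof}

\begin{proof}[Proof of Theorem \ref{t:zero}]
Let $q=(x,y,z)\in Q$ lie on $\ell\in L$, and suppose that $\kappa=\dd(q|\ell)$ and $\rho=\dd(\ell|q)$ are positive. We show that
\begin{equation}\label{e:main}
\dd(q)\geq4\kappa+2\rho.
\end{equation}

We begin by selecting two slopes. Fix a rational $\eta$ with $0<\eta<\min(\kappa,\rho)/4$, and take a tree of step $\eta$ for the slope $w$ of $\ell$. As $\dd(w|q)=\rho$, there is a first level $j$ with
$$
\gamma:=\dd(w^{(j)}|q)>0.
$$
Each of $q$ and $\ell$ determines $w^{(j-1)}$. Adding it to the base therefore preserves $\kappa,\rho,\gamma$, and does not increase $\dd(q)$. After doing so, we have $\dd(w^{(j)})\leq\eta$.

Let $\ell_1,\ell_2$ be conjugates of $\ell$ over $q$, independent over $q$. Let $w_1,w_2$ be their slopes and $V_\nu=w_\nu^{(j)}$, numbered so that $\rad V_1\leq\rad V_2$. Then $\dd(V_2|q,V_1)=\gamma$, so $V_1\neq V_2$. Let $\omega_\nu$ be the first element of $V_\nu$, and put
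$$
\delta=\frac{\rad V_2}{|\omega_1-\omega_2|+\rad V_2}\,.
$$

Take a tree for $x$, of step $\theta$ small in terms of $\kappa$ and $\gamma$. For $1\leq k\leq J$, put
$$
\Delta(k)=\dd(x^{(k)}|x^{(k-1)},\ell),\qquad\Delta_\nu(k)=\dd(x^{(k)}|x^{(k-1)},\ell_\nu,V_1,V_2).
$$
By conjugacy, $\Delta_\nu(k)\leq\Delta(k)\leq\theta$. We have $\sum_k\Delta(k)=\kappa$. Also $\sum_k\Delta_\nu(k)\geq\kappa-\eta$, because $\dd(V_1,V_2|\ell_\nu)\leq\eta$. Hence
\begin{equation}\label{e:align}
\sum_k\min_\nu\Delta_\nu(k)\geq\sum_k\big(\Delta_1(k)+\Delta_2(k)-\Delta(k)\big)\geq\kappa-2\eta.
\end{equation}

Now divide the levels into windows. Let $k_0=0$. Given $k_t$, put $R_t=\rad x^{(k_t)}$, and let $k_{t+1}$ be the first level $k$ with $\rad x^{(k)}<\delta R_t$. If there is none, set $k_{t+1}=J+1$ and stop.

Apply Lemma \ref{l:few} over $V_1$, with
$$
(P,\Lambda)=(q,\ell_2),\quad\xi=x,\quad\upsilon=y-\omega_1x,\quad\sigma=w_2-\omega_1,\quad u=V_2.
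$$
Here $\sigma\neq0$, as $V_1$ and $V_2$ are disjoint. The hypothesis on $u$ holds by (T2), since $\delta|\sigma|\leq\rad V_2$. We conclude that at most $T=3+2/\gamma$ of the levels $k_t\in[J]$ have $\Delta_2(k_t)>0$. The number $T$ does not depend on $\theta$. Setting $\beta_{\nu,t}=\sum_{k_t<k<k_{t+1}}\Delta_\nu(k)$, we deduce from \eqref{e:align} that
\begin{equation}\label{e:sum}
\sum_t\min_\nu\beta_{\nu,t}\geq\kappa-2\eta-T\theta>0.
\end{equation}
It follows that $\delta\leq1/4$. Otherwise $x^{(k_t)}$ would determine $x^{(k_{t+1}-1)}$ by (T2), and every $\beta_{\nu,t}$ would vanish.

Add $V_1,V_2$ to the base. Then $\delta$ is definable, and $\dd(\ell_\nu|q)\geq\rho-2\eta>0$. Pass to the coordinates
$$
X=\frac{\omega_2x-y}{\omega_2-\omega_1},\qquad Y=\frac{y-\omega_1x}{\omega_2-\omega_1},\qquad Z=\frac{z}{\omega_2-\omega_1},
$$
in which $x=X+Y$. Since $|w_\nu-\omega_\nu|\leq\rad V_2\leq\frac43\delta|\omega_1-\omega_2|$, we have $|dY/dx|\leq\frac43\delta$ on $\ell_1$ and $|dX/dx|\leq\frac43\delta$ on $\ell_2$. So the two lines satisfy the slope conditions of Lemma \ref{l:window}. Put
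$$
E_t=\big(x^{(k_t)},[q]_{R_t}\big),\qquad C_t=[q]_{\delta R_t}.
$$
By (C), the pair $(\ell_\nu,x^{(k_t)})$ determines $E_t$. By (T2), the pair $(E_t,C_t)$ determines $x^{(k_{t+1}-1)}$. Therefore
$$
\dd(C_t|E_t,\ell_\nu)\geq\beta_{\nu,t}.
$$
As $E_t$ is definable from $q$, conditioning on it does not change $\dd(\ell_\nu|q)$. Thus Lemma \ref{l:window} applies over $E_t$ whenever $\min_\nu\beta_{\nu,t}>0$.

Let $s$ be the last index $t$ for which this minimum is positive. For $t<s$, the object $E_{t+1}$ determines both $E_t$ and $C_t$, because $R_{t+1}<\delta R_t$. The first inequality of Lemma \ref{l:window} gives
$$
\dd(q|E_t)-\dd(q|E_{t+1})=\dd(E_{t+1}|E_t)\geq\dd(C_t|E_t)\geq4\min_\nu\beta_{\nu,t},
$$
the last step being trivial if the minimum is zero. The second inequality gives
$$
\dd(q|E_s)\geq4\min_\nu\beta_{\nu,s}+2(\rho-2\eta).
$$
Adding these and using \eqref{e:sum}, we obtain
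$$
\dd(q)\geq4(\kappa-2\eta-T\theta)+2(\rho-2\eta).
$$
Enlarging the base can only have decreased $\dd(q)$, so this holds over the original base too. Letting $\theta\to0$, and then $\eta\to0$, proves \eqref{e:main}.

We now deduce that finite configurations satisfy
\begin{equation}\label{e:fin}
I\ll_\varepsilon N^\varepsilon\big(m^{1/2}n^{2/3}+m+n\big).
\end{equation}
If this fails for some $\varepsilon>0$, take a sequence of configurations along which the ratio of the two sides tends to infinity. Then $N\to\infty$, and we pass to the ultrapower. By (D2), there is an incidence $(q,\ell)$ with
$$
h:=\dd(q,\ell)\geq\varepsilon+\max\big\{\tfrac12\dim Q+\tfrac23\dim L,\ \dim Q,\ \dim L\big\}.
$$
Thus $\kappa\geq h-\dim L>0$ and $\rho\geq h-\dim Q>0$. Now \eqref{e:main} gives $6h\leq3\dim Q+4\dim L$, a contradiction.

For $n\leq m^{3/2}$ we have $N\ll m^{3/2}$ and $n\leq m^{1/2}n^{2/3}$, so \eqref{e:fin} implies the theorem. For $n>m^{3/2}$, Theorem \ref{t:all} gives $I\ll n$.
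\end{proof}

\begin{proof}[Proof of Corollary \ref{c:iso}]
Work over the algebraic closure, with $i^2=-1$. Associate to $a\in\F^3$ the line \eqref{e:line} with
$$
(w,\lambda,\mu)=(a_1+ia_2,\ a_3,\ -a_1+ia_2),
$$
so that $\|a\|=\lambda^2-w\mu$. In these coordinates, the isotropic directions are $(1,-x,x^2)$ for $x\in\F$, and $(0,0,1)$. After a generic rotation, none of the given lines has the last direction. Any other isotropic line can be written as
$$
\{(w,\ y-wx,\ z-xy+wx^2):\ w\in\F\}
$$
for a unique $(x,y,z)$. Its points correspond precisely to the lines \eqref{e:line} through $(x,y,z)$. This proves the first claim.

For the second, associate to the circle with centre $o\in\R^2$ and radius $R$ the two points $(o,\pm iR)\in\C^3$. Associate to a directed point at $P$, with unit normal $v$, the isotropic line $\{(P+tv,it):t\in\C\}$. Distinct tangencies give distinct incidences, so the first claim applies.
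\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dist}]
We may pass to the algebraic closure, where $t$ is a square. We use the following facts, established in \cite{Ru}; see Theorem 2 and Lemmas 8, 9 and 11 there. The set $A$ gives rise to families $L_1,L_2$ of $n$ lines, each in a regular linear complex, such that pairs at distance $t$ correspond to pairs of meeting lines in $L_1\times L_2$. The families coincide if $t=0$, and are disjoint otherwise. Under our hypotheses, at most $n^{1/2}$ lines of either family are concurrent, and there are $O(n^{3/2})$ points where a line of $L_1$ meets a different line of $L_2$.

Let $k_0$ be a large absolute constant. Pairs of equal lines, and pairs meeting at points that lie on fewer than $k_0$ lines of each family, contribute $O(n^{3/2})$. For $k\geq k_0$, let $m_k$ be the number of points lying on at least $k$ lines of one of the families. Since $n\leq p^2$, Theorem \ref{t:all} gives $km_k\ll(m_kn)^{3/5}+m_k+n$. Hence
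$$
m_k\ll\frac{n^{3/2}}{k^{5/2}}+\frac nk\,.
$$
The number of remaining pairs is $\ll\sum k^2m_k$, the sum being over $k=2^jk_0\leq n^{1/2}$. This is $O(n^{3/2})$.
\end{proof}

\end{document}
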